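\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\X}{\mathbb X}
\newcommand{\Hp}{\mathcal H^+}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\s}{\mathfrak s}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Gerbe-like constraints from instantons]{Gerbe-like constraints from instantons and exotic monodromy of elliptic surfaces}
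\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By work of Baraglia--Konno and Adachi, an odd Seiberg--Witten invariant forces an identity between degree two classes of a smooth family of 4-manifolds. We prove that an odd Donaldson invariant forces a new identity of this kind. It yields $b_2(X)$ independent non-smoothable loops of homeomorphisms on every simply connected spin elliptic surface $X$. On the $K3$ surface these are 22 loops, all of which satisfy the Seiberg--Witten identity.

We then compare the trivializations of gerbes given by five Seiberg--Witten basic classes. The comparison is a homomorphism from the Torelli group to $\Z/2$, and on the monodromy of a multiple fiber it is the winding number of a modular unit. It follows that every simply connected minimal elliptic surface with odd geometric genus and a fiber of multiplicity at least 6 has exotic diffeomorphisms. This includes irreducible 4-manifolds that are not spin.
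\end{abstract}

\maketitle

\section{Introduction}

Since the work of Ruberman \cite{Ru}, moduli spaces attached to families of 4-manifolds have been a main source of information about diffeomorphism groups. For a smooth oriented family $X\to\X\to B$, write $T_B\X$ for the vertical tangent bundle and $\Hp(\X)$ for the bundle of self-dual harmonic 2-forms. Baraglia--Konno \cite{BK1} proved that
\begin{equation}\label{eq:BK}
  c_1(\ind D_\s)\equiv w_2(\Hp(\X)) \pmod 2
\end{equation}
when $b_1(X)=0$, $b^+(X)\equiv3\bmod4$, and $\s$ is a family of spin$^c$ structures with odd Seiberg--Witten invariant. For the $K3$ surface, this identifies $w_2(\Hp(\X))$ with the obstruction $\alpha\in H^2(B;\Z/2)$ to a spin structure on $T_B\X$. Adachi \cite{Ad1} lifted that equality to a canonical isomorphism of $O(1)$-gerbes. He then treated homology tori with odd determinant and asked what holds for other 4-manifolds \cite{Ad2}.

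Two applications of \eqref{eq:BK} concern us. The first is that $\pi_1\Diff(K3)\to\pi_1\Homeo(K3)$ is not surjective \cite{BK2}. It rests on the single invariant $\alpha\in\Z/2$, because $K3$ has only one basic class. The second is that irreducible 4-manifolds can have \emph{exotic} diffeomorphisms, which are isotopic to the identity topologically but not smoothly \cite{BK3}. The simply connected irreducible examples found there and in \cite{KLMM,Ko,ME,YZ} are all spin, with signature divisible by 32.

We go further in both directions. Instantons give identities which do not follow from \eqref{eq:BK}, even for $K3$. Canonical trivializations of gerbes can be compared with each other, and this detects diffeomorphisms with no assumption on $w_2(X)$ or the signature.

\subsection{Main results}

Throughout, $X$ is a closed, oriented, simply connected smooth 4-manifold with $b^+=b^+(X)\equiv3\bmod4$. We write $p_1$ and $e$ for the Pontryagin and Euler classes of $T_B\X$.

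Let $\lambda\in H^2(X;\Z)$ be a class which is not divisible by 2 and satisfies $\lambda^2\equiv(1+b^+)/2\bmod4$. There is a unique $SO(3)$-bundle on $X$ with $w_2\equiv\lambda$ and Pontryagin number $-3(1+b^+)/2$. Its moduli space of anti-self-dual connections is finite for a generic metric. If the number of points is odd, we say that $\lambda$ \emph{has odd Donaldson invariant}.

\begin{theorem}\label{thm:instanton}
Suppose that $\lambda$ has odd Donaldson invariant. Let $X\to\X\to B$ be a smooth oriented family over a closed oriented surface whose monodromy preserves $\lambda$ and an orientation of $\Hp(\X)$. Then every extension $\tilde\lambda\in H^2(\X;\Z)$ of $\lambda$ satisfies
\[
  \langle w_2(\Hp(\X)),[B]\rangle\equiv
  \frac16\int_\X\bigl(2\tilde\lambda^3+\tilde\lambda\,p_1+3\tilde\lambda\,e\bigr)\pmod2 .
\]
\end{theorem}

Let $E(n)_{p,q}$ be the relatively minimal elliptic surface over $\PP^1$ with $\chi(\OO)=n$ and two multiple fibers of coprime multiplicities $p,q\geq1$. It is simply connected, with $b^+=2n-1$, $b_2=12n-2$ and $2\chi+3\sigma=0$. It is spin exactly when $n$ is even and $pq$ is odd \cite[Section 3.3]{GS}. The $K3$ surface is $E(2)_{1,1}$.

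Let $\Lambda^+\to\X$ be the rank 3 bundle of vertical self-dual 2-forms. Then $w_2(\Lambda^+)=w_2(T_B\X)$ and $p_1(\Lambda^+)=p_1+2e$. If $T_B\X$ is spin, $p_1(\Lambda^+)$ is divisible by 4 for topological reasons. For $K3$, the identity \eqref{eq:BK} controls the first obstruction to trivializing $\Lambda^+$. Theorem \ref{thm:instanton} controls the parity of the second.

\begin{theorem}\label{thm:eight}
Let $X=E(n)_{p,q}$ be spin. Let $X\to\X\to B$ be a smooth family over a closed oriented surface, with $T_B\X$ spin and with trivial monodromy on $H^2(X;\Z)$. Then $p_1(\Lambda^+)$ is divisible by 8 in $H^4(\X;\Z)$.
\end{theorem}

\begin{theorem}\label{thm:loops}
Let $X=E(n)_{p,q}$ be spin. There are $\gamma_1,\dots,\gamma_{12n-2}\in\pi_1\Homeo(X)$ such that $\sum k_i\gamma_i$ lies in the image of $\pi_1\Diff(X)$ only if every $k_i$ is even. The bundles over $S^2$ defined by the $\gamma_i$ have spin total spaces.
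\end{theorem}

For $K3$ the loop of \cite{BK2} has $\alpha\neq0$. Together with ours it gives 23 loops which are independent modulo 2 and modulo smooth loops, in the sense of the theorem.

We turn to $\pi_0$. The \emph{Torelli group} of $X$ is the kernel of the action of $\pi_0\Diff^+(X)$ on $H^2(X;\Z)$. Its nontrivial elements are exotic \cite{Q,GGHKP}. Put $r(p)=\max(0,\lfloor p/2\rfloor-2)$.

\begin{theorem}\label{thm:torelli}
For $n\geq2$ even, the Torelli group of $E(n)_{p,q}$ surjects onto $(\Z/2)^{r(p)+r(q)}$. The homomorphism is already surjective on the monodromy group of a holomorphic family of projective surfaces.
\end{theorem}

These surfaces are minimal, hence irreducible \cite{Kot}. When $pq$ is even they are not spin. For instance $E(2)_{6,1}$ is an irreducible 4-manifold homeomorphic to $3\C\PP^2\#19\overline{\C\PP}{}^2$, and it has an exotic diffeomorphism.

Several questions remain open. We do not know whether $p_1(\Lambda^+)$ always vanishes in Theorem \ref{thm:eight}. Theorem \ref{thm:torelli} says nothing if $n$ is odd or $p,q\leq5$. Neither method decides whether the boundary Dehn twist of the punctured $E(4)_{1,1}$ is trivial.

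\subsection{Outline of the proof}

In the setting of Theorem \ref{thm:instanton}, the instantons on the fibers form a closed orientable surface with odd degree over $B$, and its $w_2$ vanishes. The difficulty is that its tangent bundle involves a \emph{real} index bundle, whose $w_2$ is not seen by the Chern character, and that this index involves a universal bundle about which we know very little. We observe that in low dimensions the adjoint bundle of a $U(2)$-bundle is stably complex. This reduces the computation to a complex index, in which all the unknown terms have even coefficients. Instantons were used earlier for families in \cite{Ru} and, for definite manifolds, in \cite{Ba1}.

For Theorem \ref{thm:torelli}, an odd Seiberg--Witten invariant trivializes the determinant line of the Dirac operator over a circle, canonically up to even degree. We obtain this from the spin bordism class of the moduli space, an idea taken from \cite{Sa,KM,KLMM}; see also \cite{Ba2}. For five spin$^c$ structures in arithmetic progression, the fourth difference of the determinant lines is canonically flat. Konno \cite{Ko} used the corresponding relation $(L-1)^4=0$ in $K$-theory to frame the index for one spin$^c$ structure on a spin manifold. We instead use five gauge-theoretic trivializations at once, and measure their winding against the flat connection. For the multiples of a multiple fiber, the Bismut--Lebeau formula turns this into the winding number of a quotient of theta functions.

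\subsection{Organization of the paper}

Section \ref{sec:instanton} proves Theorem \ref{thm:instanton}. Section \ref{sec:compare} constructs the homomorphisms to $\Z/2$, and Section \ref{sec:fibers} evaluates them on families of elliptic surfaces. These two sections are independent of Section \ref{sec:instanton}. Section \ref{sec:proofs} deduces the remaining theorems. Appendix \ref{app} contains a lemma on modular units.

\section{A constraint from instantons}\label{sec:instanton}

\subsection{The index bundle}

Fix fiberwise metrics on a family $X\to\X\to B$. For a real or complex vector bundle $W\to\X$ with a connection, consider the fiberwise operator
\[
  \delta_W=d^*\oplus d^+\colon\Omega^1(W)\to\Omega^0(W)\oplus\Omega^+(W).
\]
Its index defines homomorphisms $KO(\X)\to KO(B)$ and $K(\X)\to K(B)$, which commute with realification. For the trivial real line bundle, $\ind\delta_\R=-1-\Hp(\X)$. For complex $W$, the families index theorem gives
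\[
  \operatorname{ch}(\ind\delta_W)=-\int_{\X/B}\operatorname{ch}(W)\Bigl(2+\frac{p_1}6+\frac e2+\cdots\Bigr),
\]
where the omitted terms have degree at least 8. Let $\mathcal L$ be a line bundle on $\X$ whose Chern class $x$ restricts to $\lambda$ on the fibers. Then
\begin{equation}\label{eq:rank}
  \operatorname{rank}\ind\delta_{\mathcal L}=-(\lambda^2+1+b^+).
\end{equation}
If $B$ is a closed oriented surface, we also get
\begin{equation}\label{eq:J}
  -\langle c_1(\ind\delta_{\mathcal L}),[B]\rangle=J(x):=\frac16\int_\X(2x^3+xp_1+3xe).
\end{equation}

\begin{lemma}\label{lem:KO}
Let $V$ be a Hermitian bundle of rank 2 on a finite complex $Y$ of dimension at most 7. Then
\[
  \mathfrak{su}(V)=(2V-\det V)_\R-3\quad\text{in }KO(Y).
\]
\end{lemma}

\begin{proof}
Consider the difference of the two sides on $BU(2)$. It is an oriented virtual bundle of rank 0. Both sides have $w_2\equiv c_1$. The left side has Pontryagin class $c_1^2-4c_2$ and the right side has $2(c_1^2-2c_2)-c_1^2$, which is the same. So the difference is spin, and its class $p_1/2$ vanishes because $H^4(BU(2);\Z)$ is torsion free. Its classifying map therefore lifts to $B\mathrm{String}$, which is 7-connected.
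\end{proof}

\begin{proposition}\label{prop:index}
Let $X\to\X\to M$ be an oriented family over a closed surface, which need not be orientable, and assume that $\Hp(\X)$ is orientable. Let $\mathcal L$ be a line bundle on $\X$ whose Chern class restricts to a class $\lambda$ of even square. Let $\mathfrak g\to\X$ be an oriented real bundle of rank 3 with $w_2(\mathfrak g)\equiv\lambda$ on the fibers. Then $\ind\delta_{\mathfrak g}$ is orientable, and
\[
  w_2(\ind\delta_{\mathfrak g})\equiv c_1(\ind\delta_{\mathcal L})+w_2(\Hp(\X)).
\]
\end{proposition}

\begin{proof}
Since the fibers are simply connected, $w_2(\mathfrak g)-c_1(\mathcal L)$ is pulled back from $H^2(M;\Z/2)$. Every class in this group has an integral lift. Hence $\mathfrak g=\mathfrak{su}(V)$ for a Hermitian bundle $V$ with $\det V=\mathcal L\otimes\ell$, where $\ell$ is a line bundle on $M$. By Lemma \ref{lem:KO},
\[
  \ind\delta_{\mathfrak g}=\bigl(2\ind\delta_V-\ell\otimes\ind\delta_{\mathcal L}\bigr)_\R+3+3\Hp(\X).
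\]
The right side is orientable. The term $2\ind\delta_V$ has even first Chern class. Tensoring by $\ell$ changes $c_1(\ind\delta_{\mathcal L})$ by $c_1(\ell)$ times the rank \eqref{eq:rank}, which is even.
\end{proof}

\subsection{The moduli space}

\begin{proof}[Proof of Theorem \ref{thm:instanton}]
We may assume that $B$ is connected. For $k\geq0$, let $\M_k$ be the space of pairs consisting of a point $b\in B$ and an isomorphism class of anti-self-dual $SO(3)$-connections on $\X_b$ with $w_2\equiv\lambda$ and Pontryagin number $4k-3(1+b^+)/2$. Its expected dimension is $2-8k$.

There are no flat connections, since $X$ is simply connected and $\lambda\not\equiv0\bmod2$. Reducible connections occur only for metrics in a countable union of submanifolds of codimension $b^+\geq3$. The generic metrics theorem and the Sard--Smale theorem \cite[Section 4.3]{DK} therefore show the following for a generic family of metrics: every $\M_k$ consists of connections with holonomy $SO(3)$ and is a manifold of the expected dimension. In particular $\M_k$ is empty for $k>0$. By Uhlenbeck compactness \cite[Section 4.4]{DK}, $\M=\M_0$ is a closed surface.

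The fiber of the projection $f\colon\M\to B$ over a regular value is a regular moduli space on $X$. So $f$ has odd degree modulo 2.

The connections in $\M$ have no nontrivial automorphisms. Hence there is a universal bundle $\mathfrak g\to f^*\X$ of rank 3, and
\[
  T\M=f^*TB+\ind\delta_{\mathfrak g}\quad\text{in }KO(\M).
\]
Take $\mathcal L\to\X$ with $c_1(\mathcal L)=\tilde\lambda$. The square $\lambda^2$ is even because $b^+\equiv3\bmod4$, so Proposition \ref{prop:index} applies to $f^*\X$. It shows that $\M$ is orientable, and therefore that
\[
  0=w_2(T\M)\equiv f^*\bigl(c_1(\ind\delta_{\mathcal L})+w_2(\Hp(\X))\bigr).
\]
Evaluate this on $[\M]$ and use \eqref{eq:J}.
\end{proof}

\begin{remark}
Suppose that $X$ is spin and $b^+\equiv3\bmod8$, and that $\lambda$, $\mu$ and $\lambda+\mu$ all have odd Donaldson invariant. Their squares are $2$ modulo 4, so $\lambda\cdot\mu$ is odd. For a family as in Theorem \ref{thm:instanton} which preserves $\lambda$ and $\mu$, Wu's formula gives
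\[
  J(\tilde\lambda+\tilde\mu)-J(\tilde\lambda)-J(\tilde\mu)\equiv\int_\X Sq^2(\tilde\lambda\tilde\mu)\equiv\langle\alpha,[B]\rangle .
\]
Hence $\alpha=w_2(\Hp(\X))$. On $K3$, every class of square $2$ modulo 4 has odd Donaldson invariant \cite{Kr}. So instantons recover the identity of \cite{BK1,Ad1} for these families. In particular, the spin assumption on $T_B\X$ in Theorem \ref{thm:eight} is automatic for $K3$.
\end{remark}

\section{Comparison of Seiberg--Witten gerbes}\label{sec:compare}

Call a spin$^c$ structure on $X$ \emph{odd} if its Seiberg--Witten moduli space has expected dimension 0 and its invariant is odd. The complex index of its Dirac operator is then $(1+b^+)/2$. This is an even number, which we denote by $2m$.

\subsection{Admissible trivializations}

Fix an odd spin$^c$ structure. In this subsection, a family means a smooth family with this spin$^c$ fiber over a compact connected oriented manifold $B$ of dimension 1 or 2, with $\Hp(\X)$ oriented. Choose fiberwise metrics and reference connections. Let $D$ be the resulting family of Dirac operators and $\D=\det\ind D$.

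Since $b^+\geq3$, a generic family of perturbations has no reducible solutions. Such a family can be chosen to extend a given generic one on $\partial B$. The moduli space $f\colon\M\to B$ is then a compact oriented manifold of the same dimension as $B$, and $f$ has odd degree. Put the solutions in Coulomb gauge. The constant gauge transformations define a line bundle $\OO(1)\to\M$. Scaling the zeroth order terms of the linearized equations to zero gives a stable isomorphism, canonical up to homotopy,
\begin{equation}\label{eq:TM}
  T\M\oplus f^*\Hp(\X)\oplus\R\cong f^*TB\oplus\bigl(f^*\ind D\otimes\OO(1)\bigr)_\R .
\end{equation}
The complex determinant of the last summand is $f^*\D\otimes\OO(m)^{\otimes2}$.

Now let $B=S^1$, with its bounding spin structure. Let $h$ be an oriented trivialization of $\Hp(\X)$ and $\tau$ a nowhere vanishing section of $\D$. Through $\tau$, the bundle $\OO(m)$ becomes a square root of the determinant above, so the last summand of \eqref{eq:TM} acquires a spin structure. Thus $\M$ is a closed spin 1-manifold. We set
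\[
  \varepsilon(\tau,h)=[\M]\in\Omega_1^{\mathrm{Spin}}=\Z/2 .
\]

\begin{lemma}\label{lem:relative}
Consider a family over a surface $B$, with $\tau$ and $h$ given on $\partial B$. The sum of $\varepsilon(\tau,h)$ over the boundary circles is
\[
  \langle c_1(\D,\tau)+w_2(\Hp(\X),h),[B,\partial B]\rangle\bmod2 .
\]
\end{lemma}

\begin{proof}
For a compact oriented surface with a spin structure on its boundary, the relative number $w_2$ of the tangent bundle is the spin bordism class of the boundary. For $B$ this is zero, and for $\M$ it is the sum in question. The bundle $\OO(m)$ is defined on all of $\M$. So by \eqref{eq:TM}, the relative class $w_2(T\M)$ is the pullback of $c_1(\D,\tau)+w_2(\Hp(\X),h)$. Since $f$ has odd degree, the lemma follows.
\end{proof}

Apply the lemma to a cylinder. It shows that $\varepsilon(\tau,h)$ is independent of the perturbation, and that multiplying $\tau$ by a function of degree $k$ adds $k$ to it. We call $\tau$ \emph{admissible for $h$} if $\varepsilon(\tau,h)=0$. Admissible sections exist, and any two differ by a function of even degree. This is the trivialization, over circles, of the gerbe underlying \eqref{eq:BK}.

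\subsection{The homomorphism}

Let $\s$ be a spin$^c$ structure and $L$ a line bundle on $X$ such that $\s\otimes L^a$ is odd for $a=0,1,2,3,4$. Let $G\subset\pi_0\Diff^+(X)$ be the subgroup which preserves $\s$, $L$ and the orientation of $H^+(X)$. It contains the Torelli group.

Consider a bundle with monodromy in $G$ over a base of dimension at most 2. Since $X$ is simply connected, $\s$ and $L$ extend to the total space. Over a circle the extensions are unique up to isomorphism. Choose fiberwise metrics, a horizontal distribution, and unitary connections for $\s$ and $L$. The determinant line $\D_a$ for $\s\otimes L^a$ then carries the Quillen metric and the Bismut--Freed connection $\nabla$. By \cite{BF}, its Chern form is the degree two part of
\[
  \int_{\X/B}\hat A(T_B\X)\exp\bigl(\tfrac12c_1(\s)+a\,c_1(L)\bigr),
\]
where characteristic classes stand for their Chern--Weil forms. This is a polynomial in $a$ of degree at most 3.

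For $\phi\in G$, take the mapping torus of $\phi$, a trivialization $h$, and sections $\tau_a$ of $\D_a$ admissible for $h$. Define
\[
  \omega_a=\frac1{2\pi}\im\int_{S^1}\frac{\nabla\tau_a}{\tau_a},
  \qquad
  \Theta(\phi)=\sum_{a=0}^4(-1)^a\binom4a\omega_a\in\R/2\Z .
\]

\begin{proposition}\label{prop:hom}
The value $\Theta(\phi)$ is independent of all choices, and $\Theta$ is a homomorphism $G\to\Z/2\Z$.
\end{proposition}

\begin{proof}
Take a family over a compact connected oriented surface $B$, with the choices above made on each boundary circle. Extend the geometric data over $B$. By Stokes' theorem,
\[
  \sum_{\partial B}\omega_a=\langle c_1(\D_a,\tau_a),[B,\partial B]\rangle-\int_Bc_1(\D_a,\nabla).
\]
By Lemma \ref{lem:relative}, the first term is an integer whose parity does not depend on $a$. The second is a polynomial in $a$ of degree at most 3. Taking the fourth difference gives $\sum_{\partial B}\Theta=0$ in $\R/2\Z$. A cylinder now shows that $\Theta$ is well defined, and a pair of pants shows that it is a homomorphism.

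It remains to see that $\Theta(\phi)$ is an integer. By the holonomy theorem \cite{BF}, $\omega_a$ modulo $\Z$ is the adiabatic limit of the reduced eta invariant $\xi_a$ of the Dirac operator on the mapping torus, up to a sign independent of $a$. The Atiyah--Hirzebruch spectral sequence gives $\Omega_5^{\mathrm{Spin}^c}(\C\PP^\infty)=0$. So the mapping torus bounds, together with $\s$ and $L$. By the index theorem of \cite{APS}, $\xi_a$ is congruent modulo $\Z$ to a polynomial in $a$ of degree at most 3. Its fourth difference is therefore an integer for every metric, and also in the limit.
\end{proof}

\section{Families of multiple fibers}\label{sec:fibers}

From now on $X=E(n)_{p,q}$, with $n\geq2$ even. Let $F$ be the reduced curve of the fiber of multiplicity $p$, assumed smooth, and let $L=\OO(F)$. The normal bundle $N=L|_F$ has order exactly $p$ in $\Pic^0(F)$. So $H^*(F,N^j)=0$ for $0<j<p$, and multiplication by the section $\varphi$ defining $F$ gives isomorphisms
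\begin{equation}\label{eq:iso}
  H^*(X,L^{j-1})\xrightarrow{\ \cong\ }H^*(X,L^j),\qquad0<j<p .
\end{equation}

Let $\s_a$ be the canonical spin$^c$ structure twisted by $L^a$. After perturbing by a large multiple of the K\"ahler form, its solutions correspond to the divisors $Z\in|aF|$. The kernel and cokernel of the linearization are $H^0(\OO_Z(Z))$ and $H^1(\OO_Z(Z))$ \cite{FM}. By \eqref{eq:iso}, for $0\leq a<p$ there is exactly one solution and both spaces vanish. Hence $\s_a$ is odd.

For $1\leq j\leq p-4$, let $\Theta_j$ be the homomorphism of Proposition \ref{prop:hom} for $\s_{j-1},\dots,\s_{j+3}$.

\subsection{Computation for projective families}

Write $\Pic^0(F)=\C/(\Z+\Z\rho)$ with $\im\rho>0$, and let $z\in\C$ represent $N$. With $\vartheta(\cdot)=\vartheta_1(\cdot,\rho)$ the odd Jacobi theta function, put
\begin{equation}\label{eq:u}
  u_j=\frac{\vartheta((j+3)z)\,\vartheta((j+1)z)^3}{\vartheta((j+2)z)^3\,\vartheta(jz)},\qquad1\leq j\leq p-4 .
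\end{equation}
The automorphy factors of $\vartheta(kz)$ are exponentials of polynomials of degree at most 2 in $k$, so they cancel in this third difference. Thus $u_j$ is a nowhere vanishing holomorphic function on the modular curve $Y_1(p)$ of elliptic curves with a point of order $p$. It is a product of Siegel units \cite{KL}.

\begin{proposition}\label{prop:winding}
Let $\mathcal X\to S$ be a holomorphic family of surfaces $E(n)_{p,q}$ over a complex manifold, with a relatively ample line bundle. Suppose that the curves $F$ form a divisor $\mathcal F\subset\mathcal X$ which is smooth over $S$. If $\phi$ is the monodromy along a loop $\gamma$ in $S$, then $\Theta_j(\phi)$ is the winding number of $u_j$ along $\gamma$, modulo 2.
\end{proposition}

To prove it, extend $L$ as $\OO(\mathcal F)$ and choose a Hermitian metric on it. The curvature of a fiberwise positive metric on the ample bundle makes $\mathcal X\to S$ a K\"ahler fibration. We use its fiber metrics and horizontal distribution. By Bismut--Gillet--Soul\'e \cite{BGS}, $\D_a$ is then the holomorphic line bundle with fibers $\det H^*(X,L^a)$, and $\nabla$ is the Chern connection of the Quillen metric. The isomorphisms \eqref{eq:iso} define nowhere vanishing holomorphic sections $\sigma_j$ of $\D_j\otimes\D_{j-1}^{-1}$.

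\begin{lemma}\label{lem:admissible}
Over $\gamma$ we can choose $h$ and $\tau_0$ so that $\tau_a=\sigma_a\cdots\sigma_1\tau_0$ is admissible for $h$, for all $0\leq a<p$.
\end{lemma}

\begin{proof}
The K\"ahler structure gives identifications $i\Omega^1\cong\Omega^{0,1}$ and $i\Omega^0\oplus i\Omega^+\cong\Omega^{0,0}\oplus\Omega^{0,2}$. Under them, $\R\oplus\Hp$ becomes the complex bundle $H^0(\OO)\oplus H^2(\OO)$, whose determinant is $\D_0$. Choose any $\tau_0$, and then choose $h$ so that $h$ and $\tau_0$ define the same spin structure on this bundle.

By solving the vortex equation for the Hermitian metric on $L^a$, we can represent the solution for $\s_a$ on each fiber with spinor $(\Phi,0)$, where $\Phi=\varphi^a$. This identifies $\M$ with the base circle and trivializes $\OO(1)$. The change of metric is harmless, since the space of metrics is convex. Up to positive constants, the linearization together with gauge fixing sends $(b,\psi,\beta)\in\Omega^{0,1}\oplus\Omega^{0,0}(L^a)\oplus\Omega^{0,2}(L^a)$ to
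\[
  \bigl(\dbar^*b-\Phi^*\psi,\ \ \dbar b-\Phi^*\beta,\ \ \dbar\psi+\dbar^*\beta+\Phi b\bigr).
\]
This operator is complex linear. It is the rolled-up mapping cone of $\Phi\colon\Omega^{0,*}\to\Omega^{0,*}(L^a)$.

Replace $\Phi$ by $t\Phi$. By \eqref{eq:iso}, the operator is invertible for every $t>0$. At $t=0$ its kernel is $H^0(L^a)\oplus H^2(L^a)$ and its cokernel is $H^0(\OO)\oplus H^2(\OO)$. Its $t$-derivative maps the first to the second by minus the adjoint of the isomorphism induced by $\Phi$. So the isomorphism \eqref{eq:TM} is homotopic to the sum of $df$ and the complex isomorphism induced by $\Phi$. The determinant of the latter takes $\tau_0$ to $\tau_a$. Hence $\M$ inherits the bounding spin structure of the base.
\end{proof}

\begin{lemma}\label{lem:norm}
The Quillen norm of $\Sigma_j=\sigma_{j+3}\,\sigma_{j+2}^{-3}\,\sigma_{j+1}^3\,\sigma_j^{-1}$ is $|u_j|^{-1}$.
\end{lemma}

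\begin{proof}
We work on one surface. For a Hermitian holomorphic line bundle $W$ on $X$, consider the canonical isomorphism
\[
  \det H^*(X,W)\otimes\det H^*(X,W\otimes L^{-1})^{-1}\cong\det H^*(F,W|_F).
\]
By the immersion formula of Bismut--Lebeau \cite[Theorem 0.1]{BL} and the anomaly formula of \cite{BGS}, the logarithm of its Quillen norm is $\int_XT\wedge\operatorname{ch}(W)$. Here $T$ is a current independent of $W$. For $W=L^k$ this is a polynomial in $k$ of degree at most 2.

For $0<k<p$, the isomorphism takes $\sigma_k$ to the canonical element $1$ of $\det H^*(F,N^k)$. Replace the metrics on $F$ and $N$ by flat ones. By the anomaly formula on a curve, this changes $\log\|1\|$ by another polynomial in $k$ of degree at most 2. For the flat metrics, the computation of Ray--Singer \cite[Section 4]{RS} gives
\[
  \|1\|^{-1}=\det(\dbar^*\dbar)^{1/2}
  =\exp\Bigl(-\frac{\pi k^2(\im z)^2}{\im\rho}\Bigr)\left|\frac{\vartheta(kz)}{\eta(\rho)}\right|,
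\]
where $\eta$ is the Dedekind function. So $\log\|\sigma_k\|+\log|\vartheta(kz)|$ is a polynomial in $k$ of degree at most 2, and its third difference vanishes.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:winding}]
For the sections of Lemma \ref{lem:admissible},
\[
  \tau_{j-1}\,\tau_j^{-4}\,\tau_{j+1}^6\,\tau_{j+2}^{-4}\,\tau_{j+3}=\Sigma_j .
\]
Hence $\Theta_j(\phi)=\frac1{2\pi}\im\int_\gamma\nabla\Sigma_j/\Sigma_j$. Since $\Sigma_j$ is holomorphic and $\nabla$ is the Chern connection, Lemma \ref{lem:norm} gives
\[
  \nabla\Sigma_j/\Sigma_j=\partial\log\|\Sigma_j\|^2=-du_j/u_j . \qedhere
\]
\end{proof}

\subsection{Construction of the family}

\begin{proposition}\label{prop:family}
There is a holomorphic family $\mathcal X\to S$ of surfaces $E(n)_{p,q}$ over a connected complex manifold, whose reduced multiple fibers are smooth over $S$, with the following properties.
\begin{enumerate}
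\item It has a relatively ample line bundle over every relatively compact open subset of $S$.
\item Its monodromy lies in the Torelli group.
\item The pairs $(\Pic^0(F),N)$ of the two multiple fibers define a map from $S$ to $Y_1(p)\times Y_1(q)$ which is surjective on fundamental groups.
\end{enumerate}
\end{proposition}

\begin{proof}
Take sections $A$ of $\OO(4n)$ and $B$ of $\OO(6n)$ on $\PP^1$ which are general among those vanishing at $0$ and $\infty$. Let $\zeta$ be the affine coordinate. Let $U=\{|s_1|<\epsilon^4,\ |s_2|<\epsilon^6\}\subset\C^2$, with $\epsilon$ small. For $s,t\in U$ consider the Weierstrass surface
\[
  W_{s,t}\colon\quad y^2=x^3+(A+s_1+t_1\zeta^{4n})\,x+(B+s_2+t_2\zeta^{6n}).
\]
These surfaces are smooth and their fibers are irreducible. The surface $W_{0,0}$ has cuspidal fibers at $0$ and $\infty$. Fix small discs $\Delta_0$ and $\Delta_\infty$ about these points.

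Let $S_p$ be the space of pairs $(s,\xi)$, where $s\in U$, the curve $E_s\colon y^2=x^3+s_1x+s_2$ is smooth, and $\xi\in E_s$ has order $p$. Define $S_q$ in the same way using $t$. Let $S\subset S_p\times S_q$ be the locus where each disc contains two distinct nodal fibers. It is the complement of a proper analytic subset. In each disc the two vanishing cycles form a basis of the first homology of a smooth fiber, since they come from a cusp.

\emph{Step 1: a torsor.} Fix a point of $S$, and let $\mathcal T$ be the sheaf on $\PP^1$ of $pq$-torsion sections of $W_{s,t}$. Its stalk is $(\Z/pq)^2$ at a smooth fiber, and is generated by the vanishing cycle at a nodal fiber. So $H^*(\Delta_0,\mathcal T)$ is computed by the map from the sum of the two nodal stalks to $(\Z/pq)^2$. This map is an isomorphism, and hence $H^*(\Delta_0,\mathcal T)=0$. It follows that
\[
  H^0(\Delta_0\setminus0,\mathcal T)=0,\qquad H^1(\Delta_0\setminus0,\mathcal T)\cong E_s[pq].
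\]
Thus there is a $\mathcal T$-torsor on $\Delta_0\setminus0$ whose monodromy about $0$ is translation by $\xi$. It is unique up to a unique isomorphism.

The monodromy matrix $M$ along $\partial\Delta_0$ has trace 1, so $1-M$ is invertible. Therefore the torsor has a unique section near $\partial\Delta_0$. Do the same on $\Delta_\infty$ with the point of order $q$, and extend by the trivial torsor outside the discs. By uniqueness, these torsors fit together over $S$.

\emph{Step 2: the surfaces.} Local sections of $\mathcal T$ act on $W_{s,t}$ by translation. Twist $W_{s,t}$ by the torsor over $\PP^1\setminus\{0,\infty\}$. Near $\zeta=0$, the result is the quotient of the base change $\zeta=w^p$ by
\[
  (w,P)\longmapsto(e^{2\pi i/p}w,\ P+\xi).
\]
This action extends freely over $w=0$. The quotient fills in a fiber of multiplicity $p$, with $F=E_s/\langle\xi\rangle$. Doing the same at $\infty$, we obtain $\mathcal X\to S$.

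\emph{Step 3: the properties.} The closure of the $pq$-torsion locus of $W_{s,t}$ is invariant under $\mathcal T$. So it defines a divisor on $\mathcal X$ of positive degree on the elliptic fibers. All these fibers are irreducible. Adding a large multiple of an elliptic fiber proves (1).

Outside the two discs, $\mathcal X$ is pulled back from the contractible space $U\times U$. So each monodromy $\phi$ can be chosen with support in the preimages $C_0,C_\infty$ of the discs. Each of these has Euler characteristic 2 and connected boundary. It has $b_1=0$ because of the vanishing cycles, and therefore $b_3=0$ and $b_2=1$. Its rational second homology is thus spanned by the class $f$ of a fiber. Hence $\phi_*x=x+\ell(x)f$ for a linear form $\ell$ on $H_2(X;\Q)$. Since $\phi_*$ is an isometry, $\ell(x)(x\cdot f)=0$ for all $x$. So $\ell=0$, which proves (2).

For $p\geq4$, the map $S_p\to Y_1(p)$ given by $(E_s,\xi)$ is a bundle of punctured discs. The pair $(\Pic^0(F),N)$ is the image of $(E_s,\xi)$ under the Fricke automorphism of $Y_1(p)$. For $p\leq3$, the map to the coarse curve $Y_1(p)$ is open and surjective with connected fibers. In both cases it is surjective on $\pi_1$. Finally, $\pi_1S\to\pi_1(S_p\times S_q)$ is surjective. This proves (3).
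\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

For the first two proofs, let $X=E(n)_{p,q}$ be spin. Let $f$ be the primitive class on the ray of a fiber, and choose $g$ with $g^2=0$ and $f\cdot g=1$. Then $H^2(X;\Z)=\langle f,g\rangle\oplus L_0$ with $L_0$ even and unimodular.

\begin{proof}[Proof of Theorem \ref{thm:eight}]
Friedman \cite[Part III]{Fr} proved that the zero-dimensional Donaldson invariant of $X$ is $\pm1$ when $w_2$ is odd on a general fiber. This can also be read from the Donaldson series computed in \cite{FS}. So for $v\in L_0$ the class
\[
  \lambda_v=g+v+\tfrac12(n-v^2)f,
\]
which has square $n$, has odd Donaldson invariant. These classes generate $H^2(X;\Z)$, because
\[
  \lambda_{v+v'}-\lambda_v-\lambda_{v'}+\lambda_0=-(v\cdot v')f .
\]

For $x\in H^2(\X;\Z)$, formula \eqref{eq:J} can be written as
\[
  J(x)=2\int_\X\Bigl(\frac{x^3}6-\frac{xp_1}{24}\Bigr)+\kappa(x),
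  \qquad\kappa(x)=\frac14\int_\X x\,(p_1+2e).
\]
The 6-manifold $\X$ is spin, so the first integral is the index of a twisted Dirac operator. Hence $\kappa(x)$ is an integer congruent to $J(x)$ modulo 2.

The bundle $\Hp(\X)$ is trivial, since the monodromy is trivial on cohomology. By Theorem \ref{thm:instanton}, $\kappa$ is even on all extensions of the $\lambda_v$. These generate $H^2(\X;\Z)$, and $\kappa$ is linear. So $p_1+2e$ pairs to a multiple of 8 with every class. The cohomology of $\X$ is torsion free by the Serre spectral sequence, and Poincar\'e duality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loops}]
A loop of homeomorphisms defines a topological bundle $\X\to S^2$. Its vertical tangent microbundle has an Euler class and a rational Pontryagin class, so $\kappa$ still makes sense. Since $2\chi+3\sigma=0$, the number $\kappa(x)$ depends only on the restriction of $x$ to a fiber. We obtain a homomorphism
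\[
  \kappa\colon\pi_1\Homeo(X)\to\Hom(H^2(X;\Z),\Q).
\]
By Theorem \ref{thm:eight}, a smooth loop whose total space is spin gives a functional with even values.

Let $a,u$ be the generators of $H^2(S^2\times S^2;\Z)$ coming from the two factors. Let $V\to S^2\times S^2$ be the $SU(2)$-bundle with $c_2=-au$. Regard $Z=\PP(V)$ as a bundle over the second sphere, with fiber $S^2\times S^2$. The class $b=c_1(\OO_{\PP(V)}(1))$ satisfies $b^2=au$ and $\int_Zabu=1$. The vertical tangent bundle is the sum of line bundles with Chern classes $2a$ and $2b$. So it is spin, and
\[
  \tfrac14(p_1+2e)=(a+b)^2=2ab+au .
\]
This class pairs to $0$ with $a$ and to $1$ with $b$.

The bundle $V$ is trivial over the product of a disc in the first sphere with the second sphere. So $Z$ contains a trivial bundle of 4-balls on which $a$ and $b$ vanish. Hence $Z$ comes from a loop of diffeomorphisms of $S^2\times S^2$ which fixes a ball.

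Now let $a',b'\in H^2(X;\Z)$ be classes of square zero with $a'\cdot b'=1$. By Freedman's theorem \cite[Section 10.1]{FQ}, there is a homeomorphism $X\cong(S^2\times S^2)\#X'$ under which they correspond to $a,b$. Extend the loop by the identity on $X'$. The result $\gamma_{a'}$ has spin total space. Classes from either summand extend with compact support in that summand, and the bundle is a product over $X'$. Therefore
\[
  \kappa(\gamma_{a'})(x)=a'\cdot x .
\]

Let $a'$ run through $f$, $g$ and the classes $g+v-\frac12v^2f$, for $v$ in a basis of $L_0$. These form a basis of $H^2(X;\Z)$, and for each of them $b'$ can be taken to be $f$ or $g$. Call the resulting loops $\gamma_i$. Every combination $\sum k_i\gamma_i$ has spin total space, and its functional has even values only if all $k_i$ are even.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torelli}]
Take the homomorphisms $\Theta_1,\dots,\Theta_{r(p)}$ for the fiber of multiplicity $p$, and the $r(q)$ corresponding ones for the other fiber. Together they map the Torelli group to $(\Z/2)^{r(p)+r(q)}$.

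Compose this map with the monodromy of the family in Proposition \ref{prop:family}. By Proposition \ref{prop:winding}, the composite is given by the winding numbers modulo 2 of the units $u_j$ on $Y_1(p)$ and $Y_1(q)$. These are linearly independent on $\pi_1Y_1(p)\times\pi_1Y_1(q)$ by Lemma \ref{lem:units} below. By Proposition \ref{prop:family}(3), the composite is surjective.
\end{proof}

\appendix
\section{Modular units modulo squares}\label{app}

The argument below, which combines bounded denominators with Gauss's lemma, follows a method of Kubert--Lang \cite[Chapter 4]{KL}.

\begin{lemma}\label{lem:units}
The winding numbers of $u_1,\dots,u_{r(p)}$ are linearly independent in $H^1(Y_1(p);\Z/2)$.
\end{lemma}

\begin{proof}
Put $z=\rho/p$ in \eqref{eq:u}. Then the $u_j$ become modular functions of $\rho$ for $\Gamma(p)$. Let $t=e^{2\pi i\rho/p}$. For $0<k<p$, the product formula reads
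\[
  \vartheta(kz)=c\,t^{p/8-k/2}\prod_{l\geq0}(1-t^{pl+p})(1-t^{pl+k})(1-t^{pl+p-k}),
\]
with a constant $c$ independent of $k$. The prefactors cancel in $u_j$, so $u_j\in\Z[[t]]$. If $j\leq r(p)$, then $p-j-3>j$, and hence
\[
  u_j=1+t^j+O(t^{j+1}).
\]

Suppose that a nonempty product $u$ of distinct $u_j$ with $j\leq r(p)$ has only even winding numbers. Then $u=v^2$ for a holomorphic function $v$ on $Y_1(p)$, meromorphic at the cusps. Let $j_0$ be the least index which occurs. After changing the sign of $v$ if necessary,
\[
  v=1+\tfrac12t^{j_0}+\cdots\in\Q[[t]].
\]
The product of $v$ with a high power of the discriminant form is a cusp form for $\Gamma(p)$ with rational coefficients. Such forms have bounded denominators \cite[Theorem 3.52]{Sh}, and so $v$ does too.

Let $d\geq1$ be least such that $2^dv$ has 2-integral coefficients. Then $2^dv$ is nonzero modulo 2, while its square $4^du$ is zero modulo 2. This is impossible, because $(\Z/2)[[t]]$ is an integral domain.
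\end{proof}

\end{document}
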